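\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qp}{\overline{\mathbb{Q}}_p}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}
\title{Bianchi groups are profinitely rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every non-uniform congruence lattice in $PSL_2(\C)$, in particular every Bianchi group, is determined by its finite quotients among all finitely generated residually finite groups. If such a group has the same finite quotients as a uniform congruence lattice, we show that it is a commensurable lattice of the same covolume. This gives rigid uniform lattices in infinitely many commensurability classes.

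The main tool is a Galois-equivariant transfer of characters from a fibred hyperbolic $3$-manifold group to any finitely generated group with the same profinite completion. Its construction combines periodic orbits of pseudo-Anosov maps with conjugacy separability.
\end{abstract}
\maketitle

\section{Introduction}
A recurring question in Geometric Group Theory is how much of an infinite group can be seen in its finite quotients. For lattices in $PSL_2(\C)$, the work of Wise \cite{Wise} and Agol \cite{Agol} on special cube complexes has led to strong answers concerning elements and subgroups. For example, finite quotients distinguish conjugacy classes: this was proved by Hamilton, Wilton and Zalesskii \cite{HWZ} for torsion-free lattices and by Minasyan and Zalesskii \cite{MZ} for all uniform lattices. Here we ask whether the finite quotients determine the lattice itself.

A finitely generated residually finite group $\Gamma$ is \emph{profinitely rigid} if every finitely generated residually finite group $\Lambda$ with $\widehat\Lambda\cong\widehat\Gamma$ is isomorphic to $\Gamma$. All lattices in $PSL_2(\C)$ are expected to be profinitely rigid (see \cite{Reid,BMRS}). Liu \cite{Liu} showed that only finitely many $3$-manifold groups share the profinite completion of a given torsion-free lattice, and rigidity within the class of lattices is the subject of a recent preprint of Xu \cite{Xu}. The difficulty in the unrestricted problem is that $\Lambda$ is not known to be linear, finitely presented or cohomologically good.

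The first profinitely rigid lattices were found by Bridson, McReynolds, Reid and Spitler \cite{BMRS}. They include the Bianchi group $PSL_2(\Z[e^{2\pi i/3}])$ and the fundamental group of the Weeks manifold. Further examples appear in \cite{BR,CW}. These arguments require the lattice to have very few representations in $PSL_2(\C)$ and, as far as we know, they have been carried out in only finitely many commensurability classes.

In this paper a \emph{congruence lattice} is a congruence subgroup of the adjoint group of a quaternion algebra defining arithmetic lattices in $PSL_2(\C)$ (see Subsection \ref{sub:arith}). All maximal arithmetic lattices are of this kind.

\begin{thm}\label{thm:main}
Every non-uniform congruence lattice in $PSL_2(\C)$ is profinitely rigid.
\end{thm}

\begin{cor}\label{cor:Bianchi}
Let $\cO_k$ be the ring of integers of an imaginary quadratic field $k$. Then $PSL_2(\cO_k)$ and $PGL_2(\cO_k)$ are profinitely rigid. So is every subgroup of $PSL_2(\cO_k)$ containing a principal congruence subgroup whose level is a power of a prime ideal.
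\end{cor}

Theorem \ref{thm:main} is deduced from the next result, which also covers uniform lattices.

\begin{thm}\label{thm:lattice}
Let $\Gamma$ be a congruence lattice in $PSL_2(\C)$ and let $\Lambda$ be a finitely generated residually finite group with $\widehat\Lambda\cong\widehat\Gamma$. Then $\Lambda$ is isomorphic to a lattice which is commensurable with $\Gamma$ and has the same covolume. In particular, there are only finitely many such $\Lambda$ up to isomorphism.
\end{thm}

Thus, for congruence lattices, rigidity among all finitely generated residually finite groups is equivalent to rigidity among lattices. We do not use any theorem on the latter. In many uniform cases our proof gives rigidity directly.

\begin{cor}\label{cor:uniform}
Let $k$ be a number field with exactly one complex place and odd narrow class number. Let $\cO$ be a maximal order in a quaternion algebra over $k$ which is ramified at all real places. Then the lattice $\cO^1/\{\pm1\}$ is profinitely rigid.
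\end{cor}

Already $k=\Q(i)$ gives infinitely many commensurability classes of uniform lattices. Non-congruence and non-arithmetic lattices are not covered by our rigidity results.

The outline of the proof is that of \cite{BMRS}: we map $\Lambda$ to a lattice and then show that the map is an isomorphism. The first step requires a new idea. A $p$-adic representation of $\Gamma$ extends to $\widehat\Gamma$ and so gives a representation of $\Lambda$, but there is no evident relation between the representations obtained for different primes. The following theorem supplies one. It needs no arithmeticity and no restriction on the character variety.

\begin{thm}\label{thm:transfer}
Let $G$ be the fundamental group of an orientable hyperbolic $3$-manifold of finite volume which fibres over the circle, with $b_1(G)\ge2$. Let $\Lambda\leqslant\widehat G$ be a finitely generated subgroup whose inclusion induces an isomorphism $\widehat\Lambda\to\widehat G$. Then for every representation $\rho:G\to GL_n(\C)$ there is a representation $\rho^\sharp:\Lambda\to GL_n(\C)$ with the following property. For every prime $p$ and every field isomorphism $\iota:\C\to\Qp$ such that $\iota\rho$ is bounded, the continuous extension of $\iota\tr\rho$ to $\widehat G$ restricts to $\iota\tr\rho^\sharp$ on $\Lambda$.

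Moreover, $\tr(\sigma\rho)^\sharp=\sigma\tr\rho^\sharp$ for all $\sigma\in\mathrm{Aut}(\C)$. Hence $\tr\rho^\sharp$ takes values in the trace field of $\rho$.
\end{thm}

The eigenvalues of the monodromy on the twisted cohomology of the fibre can be read off from first cohomology groups of $G$, and hence from those of $\Lambda$. By the Lefschetz formula and conjugacy separability, they determine the trace of each periodic orbit. This way of isolating periodic orbits was used by Liu \cite{Liu} to compare two $3$-manifold groups.

To apply it we must first prove that $G$ and $\Lambda$ have the same integral homology classes (Theorem \ref{thm:regular}). When $\Lambda$ is a $3$-manifold group, Liu \cite{Liu} proved this up to a unit of $\widehat\Z$, and Xu \cite{Xu-reg} removed the unit in the cusped case. Our argument is different and rests on a lemma of Ax and Rosenlicht about logarithmic differentials. We then use bending deformations to control the real places of the trace field. Finally, a volume estimate for fibred cones shows that the resulting map from $\Lambda$ to a lattice is injective.

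\section{Preliminaries}
\subsection{Profinite completions}
Let $G$ be a finitely generated residually finite group. A \emph{companion} of $G$ is a finitely generated subgroup $\Lambda\leqslant\widehat G$ whose inclusion induces an isomorphism $\widehat\Lambda\to\widehat G$. Every finitely generated residually finite group with the same profinite completion as $G$ is isomorphic to a companion, and conjugates of companions are companions. If $U\leqslant G$ has finite index, we identify $\widehat U$ with the closure of $U$ and set $\Lambda_U=\Lambda\cap\widehat U$. This is a companion of $U$, and $|\Lambda:\Lambda_U|=|G:U|$.

We write $H_G$ for $H_1(G,\Z)$ modulo torsion. Both $H_G$ and $H_\Lambda$ lie in the largest torsion-free abelian quotient $\widehat H_G$ of $\widehat G$, and $H_G\otimes\widehat\Z=\widehat H_G=H_\Lambda\otimes\widehat\Z$.

\subsection{Bounded representations}
A $p$-adic representation of a finitely generated group is defined over a finite extension of $\Q_p$. If it is bounded, it extends continuously to the profinite completion. We say that a field isomorphism $\iota:\C\to\Qp$ \emph{bounds} a complex representation $\rho$ if $\iota\rho$ is bounded. Any finitely generated subring of $\C$ is sent into the valuation ring $\overline\Z_p$ by some $\iota$, for some $p$. So, given finitely many representations and finitely many non-zero numbers, there is an $\iota$ which bounds the former and sends the latter to units.

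Suppose that $\iota$ bounds a representation $\rho$ of $G$. Extending $\iota\rho$ to $\widehat G$, restricting to a companion $\Lambda$ and applying $\iota^{-1}$, we get a complex representation $\rho^\iota$ of $\Lambda$. In the same way, a representation $\tau$ of $\Lambda$ bounded by $\iota$ gives a representation $\tau^\iota$ of $G$. These operations are mutually inverse and preserve irreducibility.

\begin{lemma}\label{lem:H1}
If $\iota$ bounds $\rho$, then $\dim H^1(G,\rho)=\dim H^1(\Lambda,\rho^\iota)$.
\end{lemma}

\begin{proof}
A cocycle on a finitely generated group with values in a bounded $p$-adic representation takes values in an invariant lattice, so it extends continuously to the completion. Hence both sides equal the dimension of the continuous $H^1$ of $\widehat G$.
\end{proof}

\subsection{Hyperbolic $3$-manifolds}
A torsion-free lattice in $PSL_2(\C)$ is virtually compact special \cite{Agol,Wise}. It is conjugacy separable (\cite{HWZ}, \cite[Cor. 1.4]{MZ}) and its profinite completion is torsion-free \cite[Lemma 3.3, Prop. 3.8]{MZ}. Its finitely generated abelian subgroups are virtual retracts \cite{Min}.

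We call a group \emph{fibred} if it satisfies the hypotheses on $G$ in Theorem \ref{thm:transfer}. Finite index subgroups of fibred groups are fibred, and every lattice has a fibred subgroup of finite index \cite{Agol,Wise}.

Let $G$ be fibred. The \emph{Alexander polynomial} $\Delta_G\in\Z[H_G]$ is the greatest common divisor of the minors of size $d-1$ in the Fox matrix of a presentation with $d$ generators. Let $\|\cdot\|_G$ be the Thurston norm on $H^1(G,\R)$. We need the following facts.
\begin{itemize}
\item[(T1)] $\|\cdot\|_G$ is a norm, and the fibred classes are the rational points of an open cone. A primitive fibred class has norm $|\chi(S)|$, where $S$ is its fibre \cite{Thurston}. If $U\leqslant G$ has finite index, then $\|\theta|_U\|_U=|G:U|\,\|\theta\|_G$ \cite{Gabai}, and $\theta|_U$ is fibred if and only if $\theta$ is.
\item[(T2)] If $\theta$ is fibred, then the width of the Newton polytope of $\Delta_G$ in the direction $\theta$ equals $\|\theta\|_G$ \cite{McM}.
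\item[(T3)] There is a normal subgroup $U_0\lhd G$ of finite index such that, for every $\theta\in H^1(G,\R)$, the class $\theta|_{U_0}$ lies in the closure of the fibred cone (\cite[Thm. 5.1]{Agol-fib}; see \cite{FV-norm} for this formulation).
\item[(T4)] If $\theta:G\to\Z$ is onto and the kernel of $\widehat\theta:\widehat G\to\widehat\Z$ is topologically finitely generated, then $\theta$ is fibred.
\end{itemize}
Fact (T4) follows from the vanishing theorem of Friedl and Vidussi \cite{FV}. By that theorem, if $\theta$ is not fibred then some finite cover has an infinite cyclic cover, induced by $\theta$, with infinite first Betti number. The corresponding finite cyclic covers then have unbounded first Betti numbers. This is impossible if $\ker\widehat\theta$ is topologically finitely generated.

\subsection{Periodic orbits}
Fix a fibration for a fibred group $G$, with connected fibre $S$ and pseudo-Anosov monodromy. Write $G=\Pi\rtimes\langle t\rangle$, where $\Pi=\pi_1(S)$, and let $\psi:G\to\Z$ be the projection.

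For $\gamma\in G$ with $n=\psi(\gamma)>0$, let $i(\gamma)$ be the sum of the indices of those fixed points of the $n$-th power of the monodromy whose closed flow lines are freely homotopic to $\gamma$. We call $\gamma$ \emph{essential} if $i(\gamma)\ne0$. For each $n$ there are finitely many conjugacy classes of essential elements with $\psi(\gamma)=n$. With a suitable orientation of the flow, the twisted Lefschetz formula (see \cite{Jiang}) states that
\begin{equation}\label{eq:Lef}
\sum_j(-1)^j\tr\bigl(t^n\mid H^j(\Pi,\rho)\bigr)=\sum_{\psi(\gamma)=n}i(\gamma)\tr\rho(\gamma)
\end{equation}
for every finite-dimensional representation $\rho$ of $G$ in characteristic zero. Sums over $\gamma$ are always taken over conjugacy classes.

Let $U\leqslant G$ have finite index. Since $b_1(U)\ge2$, the polynomial $\Delta_U$ is the Reidemeister torsion of the cover \cite{Turaev}, which is its Lefschetz zeta function (see \cite{Fried,Jiang}). So, after multiplying $\Delta_U$ by a signed monomial, we have
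\begin{equation}\label{eq:zeta}
\Delta_U=\exp\Biggl(\sum_{\psi(\gamma)>0}\frac{i(\gamma)}{\psi(\gamma)}\sum_{\substack{gU\in G/U\\ g^{-1}\gamma g\in U}}[g^{-1}\gamma g]\Biggr)
\end{equation}
in the completion of $\Q[H_U]$ with respect to the $\psi$-degree. Here $[\,\cdot\,]$ denotes the class in $H_U$.

\begin{lemma}\label{lem:orbits}
\begin{itemize}
\item[(a)] The essential elements are dense in $\widehat G$.
\item[(b)] Let $\gamma$ be essential and let $U_0\lhd G$ be a finite index subgroup containing $\gamma$. Then there is a finite index subgroup $U\leqslant U_0$, containing $\gamma$, such that every essential $\delta\in U$ with $\psi(\delta)=\psi(\gamma)$ is conjugate to $\gamma$ in $G$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $N\lhd G$ have finite index and consider a coset $gN$. We may assume that $\psi(g)>0$. The subgroup $(\Pi\cap N)\langle g\rangle$ corresponds to a fibred finite cover. Its monodromy is pseudo-Anosov, hence mixing, so its $m$-th power has a non-singular interior fixed point for all large $m$. Take $m\equiv1\pmod{|G:N|}$. The closed flow line through this point represents an element $\gamma\in gN$. A non-singular periodic orbit of a pseudo-Anosov map has index $\pm1$ at each of its points, with a common sign, and is not freely homotopic to any other orbit. Hence $i(\gamma)\neq0$.

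(b) Let $n=\psi(\gamma)$. By conjugacy separability there is a finite quotient $Q$ of $G$, mapping onto $G/U_0$, in which the essential classes of $\psi$-degree $n$ remain distinct. Let $e$ be the order of the image $\bar\gamma\in Q$. Let $U$ be the preimage of $\langle(\bar\gamma,n)\rangle$ under the map $G\to Q\times\Z/ne$ whose second coordinate is $\psi$. If $\delta\in U$ and $\psi(\delta)=n$, then $\bar\delta=\bar\gamma^m$ with $nm\equiv n\pmod{ne}$. So $\bar\delta=\bar\gamma$, and the claim follows.
\end{proof}

\subsection{Congruence lattices}\label{sub:arith}
Our reference for this subsection is \cite{MR}. Let $k\subset\C$ be a number field whose only complex place is the given one, and let $A$ be a quaternion algebra over $k$ ramified at all real places. Let $\bG$ be the algebraic group of automorphisms of $A$, so that $\bG(k)=A^\times/k^\times\leqslant PSL_2(\C)$. Let $\A$ be the ring of finite adeles of $k$. A \emph{congruence lattice} is a group
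$$\Gamma=\bG(k)\cap\cU,$$
where $\cU\leqslant\bG(\A)$ is a compact open subgroup. It is non-uniform if and only if $k$ is imaginary quadratic and $A\cong M_2(k)$.

By strong approximation, the group $A^1$ of elements of reduced norm $1$ is dense in $(A\otimes\A)^1$. Consequently the reduced norm identifies $\bG(k)\backslash\bG(\A)/\cU$ with a quotient of a narrow ray class group of $k$. If $\cU$ is the image of $\widehat\cO^\times$ for a maximal order $\cO$, this quotient is the narrow class group modulo squares.

\begin{rem}\label{rem:examples}
An arithmetic lattice $\Gamma\leqslant\bG(k)$ which is closed in the topology induced from $\bG(\A)$ is a congruence lattice. Indeed, it is then the intersection of a directed family of congruence lattices, and it has finite index in each of them.

Suppose that $g\in A^\times$ maps into the image of $\widehat\cO^1$, for an order $\cO$. The reduced norm of $g$ is a square at all finite places, hence a square in $k$. So a scalar multiple of $g$ lies in $\cO^1$. Therefore $\cO^1/\{\pm1\}$ is a congruence lattice. The same is true of any subgroup which contains a principal congruence subgroup of level $\mathfrak p^m$, where $\mathfrak p$ is a prime ideal, since membership is then decided at $\mathfrak p$.
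\end{rem}

\section{Integral homology classes of companions}
The goal of this section is to prove the following statement.

\begin{thm}\label{thm:regular}
If $G$ is a fibred group and $\Lambda$ is a companion of $G$, then $H_\Lambda=H_G$ in $\widehat H_G$.
\end{thm}

For a non-zero Laurent polynomial $f\in\overline\Q[H_U]$, let $W_f\leqslant H_U\otimes\Q$ be the subspace spanned by the differences of the exponents occurring in $f$.

\begin{lemma}\label{lem:factor}
There are a finite index subgroup $U\leqslant G$ and an irreducible factor $f\in\overline\Q[H_U]$ of $\Delta_U$ such that $W_f$ maps onto $H_G\otimes\Q$.
\end{lemma}

\begin{proof}
Take $U_0$ as in (T3), and let $D\subset H_G\otimes\R$ be the rational polytope whose support function is $\|\cdot\|_G$. For $U\leqslant U_0$ of finite index, let $P_U$ be the image in $H_G\otimes\R$ of the Newton polytope of $\Delta_U$. By (T1)--(T3) and continuity, the width of $P_U$ in any direction $\theta$ is $|G:U|\,\|\theta\|_G$. Thus $P_U-P_U=|G:U|\,D$.

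If $f$ divides $\Delta_U$, the image of its Newton polytope is a Minkowski summand of $|G:U|\,D$. Its edges are therefore parallel to edges of $D$. So the image of $W_f$ belongs to the finite set $\mathcal W$ of subspaces spanned by edge directions of $D$. This set does not depend on $U$.

A finite union of subgroups of infinite index is nowhere dense in the profinite topology on $H_G$. So, by Lemma \ref{lem:orbits}.(a), there is an essential $\gamma\in U_0$ whose class in $H_G$ lies in no proper subspace from $\mathcal W$. Choose $U$ as in Lemma \ref{lem:orbits}.(b). By \eqref{eq:zeta}, the part of $\log\Delta_U$ of degree $\psi(\gamma)$ is a non-zero multiple of a non-empty sum of classes of conjugates of $\gamma$. Hence the support of $\log\Delta_U$ contains an element $h\in H_U$ which maps to the class of $\gamma$.

The polynomial $\Delta_U$ equals $1$ plus terms of positive degree, so its irreducible factors $f$ can be normalized to have the same form. Then $\log\Delta_U$ is the sum of the series $\log f$, and $\log f$ is supported in $W_f$. Thus $h\in W_f$ for some $f$. By the choice of $\gamma$, the image of $W_f$ is all of $H_G\otimes\Q$.
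\end{proof}

We will use the following lemma of Ax and Rosenlicht on K\"ahler differentials.

\begin{lemma}[{\cite[Prop. 4]{Ros}}]\label{lem:Ros}
Let $E\subseteq K$ be fields of characteristic zero, let $u_1,\dots,u_r\in K^\times$, and let $c_1,\dots,c_r\in E$ be linearly independent over $\Q$. If $\sum_ic_i\,du_i/u_i=0$ in $\Omega_{K/E}$, then each $u_i$ is algebraic over $E$.
\end{lemma}

\begin{lemma}\label{lem:rational}
Let $U$ be a fibred group with companion $\Lambda$, and let $f\in\overline\Q[H_U]$ be an irreducible factor of $\Delta_U$ with $\dim W_f\ge2$. Then a finite index subgroup of $W_f\cap H_U$ is contained in $H_\Lambda$.
\end{lemma}

\begin{proof}
Write $H=H_U$, $H'=H_\Lambda$ and $b=b_1(U)$. Let $w_1,\dots,w_r$ be a basis of $L=W_f\cap H$. Multiplying by a monomial, we may assume that $f\in\overline\Q[L]$. By the Bertini--Noether theorem, we can choose an embedding $\overline\Q\subset\Qp$ for which the non-zero coefficients of $f$ are units and the reduction $\bar f$ is irreducible over $\Fp$.

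Every homomorphism $\kappa:H\to\overline\Z_p^\times$ extends continuously to $\widehat H$, so it can also be evaluated on $H'$. We call such $\kappa$ a \emph{unit character}. For a group with $d$ generators and a non-trivial character $\kappa$, the group $H^1$ with coefficients in $\kappa$ is non-zero exactly when all minors of size $d-1$ in the Fox matrix vanish at $\kappa$. Since $\Delta_U\neq0$, we have $H^1(U,\kappa)=0$ for some non-trivial unit character. By Lemma \ref{lem:H1}, some such minor $g\in\Z[H']$ for $\Lambda$ is non-zero. By the same lemma,
\begin{equation}\label{eq:fg}
f(\kappa)=0\ \Longrightarrow\ g(\kappa)=0\qquad\text{for all unit characters }\kappa\neq1.
\end{equation}

\smallskip
\emph{Step 1: two algebraic structures on one analytic germ.}
Let $\kappa_0\neq1$ be a unit character which is a smooth point of the hypersurface $\{f=0\}$. Parametrize the hypersurface near $\kappa_0$ by convergent power series in $z_1,\dots,z_{b-1}$. Let $\cM$ be the fraction field of $\Qp[[z_1,\dots,z_{b-1}]]$.

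The characters near $\kappa_0$ have the form $\kappa_0\exp\xi$, where $\xi$ is a small linear functional on $H\otimes\Z_p$. So each $h\in\widehat H$ defines a function $e_h:\kappa\mapsto\kappa(h)$ in $\cM$, and $de_h/e_h$ depends $\Z_p$-linearly on the $p$-component of $h$. As $H\otimes\Z_p=H'\otimes\Z_p$, we get an $\cM$-linear map
$$\mathcal D:H\otimes\cM=H'\otimes\cM\longrightarrow\bigoplus_i\cM\,dz_i,\qquad h\mapsto de_h/e_h.$$
It is surjective, so its kernel is a line.

Let $K$ and $K'$ be the subfields of $\cM$ generated over $\Qp$ by the $e_h$ with $h\in H$ and with $h\in H'$ respectively. Both have transcendence degree at least $b-1$, because $\mathcal D$ is surjective. So $K$ is the function field of $\{f=0\}$. By \eqref{eq:fg}, $K'$ is the function field of $\{g_0=0\}$ for some irreducible factor $g_0$ of $g$.

Put $x_i=e_{w_i}$ and $c_i=x_i\,\partial f/\partial x_i\in K$. These $c_i$ are linearly independent over $\Q$. Indeed, if $f$ divided a non-trivial rational combination of the polynomials $x_i\,\partial f/\partial x_i$, then comparing Newton polytopes would show that the quotient is constant. The exponents of $f$ would then lie in an affine hyperplane of $W_f$, which is false.

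Since $\sum_ic_i\,dx_i/x_i=0$, Lemma \ref{lem:Ros} shows that $x_1,\dots,x_r$ are algebraic over
$$E=\Qp(c_2/c_1,\dots,c_r/c_1).$$
As $r\ge2$, the $x_i$ are not all constant, so $E\ne\Qp$. The line $\ker\mathcal D$ is spanned by $\sum_iw_i\otimes c_i$. Hence it contains no non-zero vector of $H\otimes\Q_p$.

Differentiating $g_0=0$ shows that $\ker\mathcal D$ is also spanned by a vector of $H'\otimes K'=H\otimes K'$. Therefore $E\subseteq K'$, and $K''=K'(x_1,\dots,x_r)$ is algebraic over $K'$. The natural map $\Omega_{K''/\Qp}\otimes\cM\to\bigoplus_i\cM\,dz_i$ is then a surjection between spaces of dimension $b-1$, so it is injective.

\smallskip
\emph{Step 2: the $p$-component.}
Let $w\in L$. In $H'\otimes\Q_p$ we can write $Nw=v_0+\sum_{j\ge1}\alpha_jv_j$, where $N$ is a positive integer, $v_j\in H'$, and $1,\alpha_1,\alpha_2,\dots\in\Q_p$ are linearly independent over $\Q$. By Step 1, the relation
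$$\frac{d(e_w^N/e_{v_0})}{e_w^N/e_{v_0}}-\sum_{j\ge1}\alpha_j\frac{de_{v_j}}{e_{v_j}}=0$$
holds in $\Omega_{K''/\Qp}$. By Lemma \ref{lem:Ros}, $e_w^N/e_{v_0}$ is constant. So the $p$-component of $Nw-v_0$ lies in $\ker\mathcal D$ and must vanish.

Applying this to a basis of $L$, we get a positive integer $N$ and a homomorphism $B:L\to H'$ such that
$$\delta(w)=B(w)-Nw\in\widehat H$$
has zero $p$-component for all $w\in L$. We fix $N$ and $B$ for the rest of the proof. It remains to show that $\delta=0$.

\smallskip
\emph{Step 3: the other components.}
Let $Y\subset\Hom(L,\Qp^\times)$ be the image of $\{f=0\}$ under the $N$-th power map. The exponents of $f$ span $W_f$, so the hypersurface $Y$ is preserved by only finitely many translations.

Consider any $\kappa_0$ as in Step 1, and the corresponding factor $g_0$. On the germ at $\kappa_0$ we have $e_{B(w)}=\kappa_0(\delta(w))\,e_w^N$. So the image of $\{g_0=0\}$ under composition with $B$ has Zariski closure $(\kappa_0\circ\delta)\cdot Y$. Since $g$ has finitely many irreducible factors, there are only finitely many possibilities for $\kappa_0\circ\delta$.

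Let $T=\Hom(H,\Fp^\times)$ and let $Z\subset T$ be the smooth locus of $\{\bar f=0\}$. By Hensel's lemma every point of $Z$ is the reduction of some $\kappa_0$ as in Step 1. So the group homomorphism
$$T\to\Hom(L,\Fp^\times),\qquad\bar\kappa\mapsto\bar\kappa\circ\delta,$$
takes finitely many values on $Z$.

The hypersurface $\{\bar f=0\}$ is irreducible. It is not a coset of a subtorus, because its Newton polytope has dimension at least $2$. Hence $ZZ^{-1}$ contains a dense open subset of $T$, and $T=ZZ^{-1}ZZ^{-1}$. Thus our homomorphism has finite image. It is therefore trivial, as $T$ is divisible. The characters in $T$ separate the elements of $\widehat H$ with zero $p$-component, so $\delta=0$ and $NL\subseteq H'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:regular}]
Take $U$ and $f$ from Lemma \ref{lem:factor}. Then $\dim W_f\ge b_1(G)\ge2$, so Lemma \ref{lem:rational} applies to $U$ and $\Lambda_U$. Projecting to $\widehat H_G$, we see that a finite index subgroup of $H_G$ lies in $H_\Lambda$. These two groups have the same rank, and both $\widehat H_G/H_G$ and $\widehat H_G/H_\Lambda$ are torsion-free. Hence they are equal.
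\end{proof}

\section{Transfer of characters and its application to real forms}
In this section $G=\Pi\rtimes\langle t\rangle$ is fibred and $\Lambda$ is a companion of $G$. By Theorem \ref{thm:regular}, the continuous extension of any homomorphism $G\to\Z$ takes integer values on $\Lambda$. We denote it by the same letter.

\begin{lemma}\label{lem:spectrum}
Let $\tau:\Lambda\to GL_n(\C)$ be a representation. Suppose that $\tau(\lambda_0)$ does not have the eigenvalue $1$, for some $\lambda_0\in\Lambda$ with $\psi(\lambda_0)=0$. If $\iota$ bounds $\tau$, then $H^j(\Pi,\tau^\iota)=0$ for $j\ne1$, and the characteristic polynomial of $t$ on $H^1(\Pi,\tau^\iota)$ does not depend on $\iota$.
\end{lemma}

\begin{proof}
The element $\lambda_0$ lies in the closure of $\Pi$. So $\Pi$ has no non-zero invariants or coinvariants in $\tau^\iota$. Hence $H^j(\Pi,\tau^\iota)=0$ for $j\neq1$, and $H^1(\Pi,\tau^\iota)$ has dimension $d=n|\chi(S)|$.

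For $z\in\C^\times$ let $J_{z,m}=\C[X]/(X-z)^m$, on which an element $g$ of $G$ or $\Lambda$ acts as multiplication by $X^{\psi(g)}$. Define
$$h(z)=\sup_m\dim H^1(\Lambda,\tau\otimes J_{z,m}).$$
This definition does not involve $\iota$. If $\iota(z)$ is a unit, then $\iota$ bounds $J_{z,m}$. So, by Lemma \ref{lem:H1} and the inflation-restriction sequence,
$$\dim H^1(\Lambda,\tau\otimes J_{z,m})=\dim\bigl(H^1(\Pi,\tau^\iota)\otimes J_{z,m}\bigr)^{t}.$$
Therefore, for such $z$, the number $h(z)$ is the algebraic multiplicity of $z^{-1}$ as an eigenvalue of $t$ on $H^1(\Pi,\tau^\iota)$.

All these eigenvalues are sent by $\iota$ to units, because $t$ preserves the image of the cohomology of an invariant lattice. So there is a finite set $\Sigma$ of $\iota$-units with $\sum_{z\in\Sigma}h(z)=d$.

Suppose that $h(z_0)>0$ for some $z_0\notin\Sigma$. Choose $\iota'$, possibly for another prime, which bounds $\tau$ and sends $\Sigma\cup\{z_0\}$ to units. Then $t$ has more than $d$ eigenvalues on $H^1(\Pi,\tau^{\iota'})$, a contradiction. Thus the characteristic polynomial is $\prod_z(X-z^{-1})^{h(z)}$, which is independent of $\iota$.
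\end{proof}

\begin{prop}\label{prop:indep}
If $\iota$ and $\iota'$ both bound a representation $\tau$ of $\Lambda$, then $\tau^\iota$ and $\tau^{\iota'}$ have the same character.
\end{prop}

\begin{proof}
Let $\gamma\in G$ be essential, and take $U$ from Lemma \ref{lem:orbits}.(b) with $U_0=G$. Since $b_1(G)\ge2$, there are $\theta:G\to\Z$ and $\lambda_0\in\Lambda$ with $\psi(\lambda_0)=0$ and $\theta(\lambda_0)\neq0$. For a root of unity $y$, let $\alpha$ be the permutation representation $\C[G/U]$ tensored with the character $y^\theta$. It has finite image, so it is a representation of $\widehat G$. Choose $y$ so that $(\tau\otimes\alpha)(\lambda_0)$ does not have the eigenvalue $1$.

By Lemma \ref{lem:spectrum}, the left-hand side of \eqref{eq:Lef} is the same for $\tau^\iota\otimes\alpha$ and $\tau^{\iota'}\otimes\alpha$. Take $n=\psi(\gamma)$. By the choice of $U$, the character of $\alpha$ vanishes on every essential class of degree $n$ other than that of $\gamma$, and $\tr\alpha(\gamma)\ne0$. Hence $\tr\tau^\iota(\gamma)=\tr\tau^{\iota'}(\gamma)$.

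Now choose $\iota''$ bounding both $\tau^\iota$ and $\tau^{\iota'}$. After applying $\iota''$, their characters extend continuously to $\widehat G$ and agree on all essential elements. By Lemma \ref{lem:orbits}.(a) they are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
Suppose that $\iota_1$ and $\iota_2$ bound $\rho$, and set $\tau_j=\rho^{\iota_j}$. Choose $\iota$ bounding both $\tau_1$ and $\tau_2$. By Proposition \ref{prop:indep}, $\tau_j^\iota$ has the same character as $\tau_j^{\iota_j}=\rho$. So the continuous extensions of $\iota\tr\tau_1$ and $\iota\tr\tau_2$ agree on $G$, hence on $\widehat G$. Thus $\tr\tau_1=\tr\tau_2$, and we may take $\rho^\sharp=\rho^\iota$ for any $\iota$ bounding $\rho$.

If $\sigma\in\mathrm{Aut}(\C)$, then $\iota\sigma^{-1}$ bounds $\sigma\rho$ and $(\sigma\rho)^{\iota\sigma^{-1}}=\sigma\rho^\iota$. This proves the equivariance. In particular, $\tr\rho^\sharp$ is fixed by every automorphism of $\C$ which fixes the trace field of $\rho$, so it takes values in that field.
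\end{proof}

At the level of characters, transfer preserves irreducibility and commutes with direct sums, tensor products and restriction to finite index subgroups.

An irreducible representation in $SL_2(\C)$ with real character is conjugate into exactly one of $SU(2)$ and $SL_2(\R)$. We say that it has \emph{compact} or \emph{split type} accordingly. An irreducible tensor product of two such representations can be realized over $\R$ if and only if they have the same type. To show that transfer preserves compact type we use bending deformations in the sense of \cite{JM}. Below, $SU(2)$ is the group of unit quaternions in Hamilton's algebra $\mathbb H$, and an element is \emph{algebraic} if its four coordinates are algebraic numbers.

\begin{lemma}\label{lem:bend}
Suppose that $G$ is an HNN-extension of a subgroup $K$, with stable letter $a$ and associated subgroups $E$ and $a^{-1}Ea$. Let $V_1,V_2:G\to SU(2)$ be representations with algebraic values which agree on $E$. If $V_1\otimes V_2$ is irreducible on $K$, then $V_1^\sharp$ and $V_2^\sharp$ have the same type.
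\end{lemma}

\begin{proof}
Let $g\in G$ act on $\mathbb H$ by $v\mapsto V_1(g)vV_2(g)^{-1}$. This is a real form of $V_1\otimes V_2$, defined over a real number field $F$, and $E$ fixes $1\in\mathbb H$. Let $\rho_0$ be its direct sum with a trivial representation $\R e$.

Let $\beta_s$ act trivially on the pure quaternions and by the matrix $\left(\begin{smallmatrix}1&s\\ s&1+s^2\end{smallmatrix}\right)$ on the span of $1$ and $e$. It commutes with $\rho_0(E)$. So the formulas $\rho_s|_K=\rho_0|_K$ and $\rho_s(a)=\beta_s\rho_0(a)$ define a representation $G\to SL_5(F[s])$.

Regard $s$ as a transcendental complex number. The only non-zero proper $K$-invariant subspaces are $\mathbb H\otimes\C$ and $\C e$, and $\rho_s(a)$ preserves neither. So $\rho_s$ and $\rho_s^\sharp$ are irreducible. By Theorem \ref{thm:transfer}, for each $\lambda\in\Lambda$ we have $\tr\rho_s^\sharp(\lambda)=R_\lambda(s)$ with $R_\lambda\in F(s)$.

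We claim that $R_\lambda$ is regular at $0$ and that $R_\lambda(0)=\tr\rho_0^\sharp(\lambda)$. Fix an embedding $F\subset\Qp$ for which $\rho_s$ has entries in $\overline\Z_p[s]$. For any transcendental $u\in\Z_p$ it extends to an isomorphism $\iota$ with $\iota(s)=u$. So $R_\lambda(u)$ is the trace of $\lambda$ in the continuous extension of $\rho_u$. This trace is congruent to $\tr\rho_0^\sharp(\lambda)$ modulo $u$. Letting $u$ tend to $0$ proves the claim.

The $F(s)$-span of $\rho_s^\sharp(\Lambda)$ is a central simple algebra of degree $5$. It splits over $\R((s))$, whose Brauer group has exponent $2$. We obtain an absolutely irreducible representation of $\Lambda$ over $\R((s))$ with traces in $\R[[s]]$. Such a representation preserves an $\R[[s]]$-lattice. Reducing modulo $s$ gives a real representation with character $\tr(V_1^\sharp\otimes V_2^\sharp)+1$. The irreducible representation $V_1^\sharp\otimes V_2^\sharp$ occurs in it exactly once, so it can be realized over $\R$.
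\end{proof}

\begin{prop}\label{prop:compact}
Suppose that the manifold corresponding to $G$ is closed. Let $V:G\to SU(2)$ be a faithful representation with algebraic values. Then $V^\sharp$ has compact type.
\end{prop}

\begin{proof}
Since $V$ is faithful, it is irreducible on every subgroup which is not virtually abelian. In particular, we are free to replace $G$ by a finite index subgroup. The group $G$ contains a quasi-Fuchsian surface subgroup \cite{KM}, and quasiconvex subgroups of $G$ are separable virtual retracts \cite{Agol,HW}. So we may assume that the manifold contains an embedded non-separating orientable surface of genus at least $3$, whose fundamental group $C$ is quasi-Fuchsian and is the image of a retraction $r:G\to C$. Let $a_1,b_1,a_2,b_2,\dots$ be standard generators of $C$.

Define $W,W':C\to SU(2)$ as follows. The map $W$ sends $a_1,a_2,a_3$ to $V(a_1),\mathbf i,\mathbf j$ respectively. The map $W'$ sends $a_2,a_3$ to algebraic generators of the binary icosahedral group. In both cases the remaining generators are sent to $1$. We apply Lemma \ref{lem:bend} three times.

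First, cutting along the surface expresses $G$ as an HNN-extension with associated subgroup $C$, on which $V$ and $Vr$ agree. The base group $K$ properly contains $C$, since the surface is not a fibre. So $K\cap\ker r$ is a non-trivial normal subgroup of $K$, and it is not virtually abelian. Hence $V$ is irreducible on $K\cap\ker r$. As $Vr$ is irreducible on $K$, so is $V\otimes Vr$. Thus $V^\sharp$ and $(Vr)^\sharp$ have the same type.

Next, $C$ is an HNN-extension with associated subgroup $\langle a_1\rangle$, whose base group contains $a_2$ and $a_3$. Pull this splitting back to $G$ by $r$. The representations $Vr$ and $Wr$ agree on $r^{-1}\langle a_1\rangle$. Their tensor product is irreducible on $\langle a_2,a_3\rangle$, because $W$ is irreducible there and $V$ is irreducible on $\langle a_2,a_3\rangle\cap\ker W$. So $(Vr)^\sharp$ and $(Wr)^\sharp$ have the same type.

Finally, pull back the splitting of $C$ over $\langle b_1\rangle$. Both $W$ and $W'$ are trivial on $b_1$. Since the binary icosahedral group is perfect, it is the image of $\langle a_2,a_3\rangle\cap\ker W$ under $W'$. So $W\otimes W'$ is irreducible on $\langle a_2,a_3\rangle$, and $(Wr)^\sharp$ has the same type as $(W'r)^\sharp$. The last representation has finite image, so it has compact type.
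\end{proof}

\section{Proof of the main result}
Two further statements are needed. The first replaces the case-by-case exclusion of proper subgroups in \cite{BMRS}; compare also the cofinite Hopf property in \cite{BR}.

\begin{lemma}\label{lem:self}
Let $N$ be a fibred group with companion $\Lambda$. Then any homomorphism $q:\Lambda\to N$ whose image has finite index is an isomorphism.
\end{lemma}

\begin{proof}
Let $N'=q(\Lambda)$, $m=|N:N'|$ and $b=b_1(N)$. The map $q$ extends to $\widehat q:\widehat N=\widehat\Lambda\to\widehat N$, with image $\widehat{N'}$. By Theorem \ref{thm:regular}, $q$ induces an endomorphism of $H_N=H_\Lambda$, whose image has index at most $m$. So the dual endomorphism $q^*$ of $H^1(N,\R)$ satisfies $0<|\det q^*|\le m$.

Suppose that $\theta\in H^1(N,\Z)$ and that $q^*\theta$ is fibred, with connected fibre $S$. The classes $q^*\theta$ and $\theta|_{N'}$ have the same image $d\Z$. The map $\widehat q$ sends the kernel of $q^*\theta$ in $\widehat N$, which is $\widehat{\pi_1(S)}$, onto the kernel of $\theta$ in $\widehat{N'}$. By (T4), $\theta|_{N'}$ is fibred, and hence so is $\theta$.

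If $S'$ is the connected fibre of $\theta|_{N'}$, then $\widehat{\pi_1(S)}$ maps onto $\widehat{\pi_1(S')}$, so $b_1(S')\le b_1(S)$. The two surfaces are both closed or both non-closed, and (T1) gives
$$m\|\theta\|_N=d|\chi(S')|\le d|\chi(S)|=\|q^*\theta\|_N.$$

Let $F\subset H^1(N,\R)$ be the intersection of the fibred cone with the open unit ball. It is a non-empty finite union of open polytopes. We have shown that $(q^*)^{-1}$ sends the rational points of $F$ into $\frac1mF$. Comparing volumes, we get $m^b\le|\det q^*|\le m$. Since $b\ge2$, it follows that $m=1$.

Thus $\widehat q$ is surjective. Finitely generated profinite groups are Hopfian, so $\widehat q$ is injective, and therefore so is $q$.
\end{proof}

From now on $\Gamma=\bG(k)\cap\cU$ is a congruence lattice and $\Lambda$ is a companion of $\Gamma$. Let $c:\widehat\Gamma\to\cU$ be the continuous extension of the inclusion.

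\begin{prop}\label{prop:adele}
There is $x\in\bG(\A)$ such that $x\,c(\Lambda)\,x^{-1}\subseteq\bG(k)$.
\end{prop}

\begin{proof}
Some finite index normal subgroup of $\Gamma$ lifts to $\cO^1$ for an order $\cO$ in $A$. Any two lifts to $A^1$ agree on squares. So we can choose a fibred finite index normal subgroup $G\lhd\Gamma$ with a lift $\rho:G\to\cO^1$ which is equivariant under $\Gamma$. Let $\widehat\rho:\widehat G\to\widehat\cO^1\subset A\otimes\A$ be its continuous extension. We also regard $\rho$ as a representation in $SL_2(\C)$, with traces in $k$.

Every finite place of $k$ is induced by some $\iota$, and every $\iota$ bounds $\rho$. So Theorem \ref{thm:transfer} shows that, for $\lambda\in\Lambda_G$, the reduced trace of $\widehat\rho(\lambda)$ is the principal adele $\tr\rho^\sharp(\lambda)\in k$.

Since $\rho^\sharp$ is irreducible, there are $\lambda_1,\dots,\lambda_4\in\Lambda_G$ such that the matrix $(\tr\rho^\sharp(\lambda_i\lambda_j))$ is invertible. The elements $\widehat\rho(\lambda_i)$ then form an $\A$-basis of $A\otimes\A$, in which every element of $\widehat\rho(\Lambda_G)$ has coordinates in $k$. Hence the $k$-span $A'$ of $\widehat\rho(\Lambda_G)$ is a quaternion algebra over $k$ with $A'\otimes\A=A\otimes\A$. In particular, $A$ and $A'$ are isomorphic at all finite places.

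Suppose that $k$ has a real place, and extend it to $\sigma\in\mathrm{Aut}(\C)$. Then $A$ is ramified at this place, so $\Gamma$ is uniform and $\sigma\rho$ is conjugate to a faithful representation in $SU(2)$ with algebraic values. By Proposition \ref{prop:compact}, $(\sigma\rho)^\sharp$ has compact type. Its character is $\sigma\tr\rho^\sharp$, so $A'$ is also ramified at this place.

By the Albert--Brauer--Hasse--Noether theorem there is a $k$-algebra isomorphism $A'\to A$. It extends to an automorphism of the $\A$-algebra $A\otimes\A$, that is, to an element $x\in\bG(\A)$. For $\lambda\in\Lambda$ and $\mu\in\Lambda_G$, the automorphism $c(\lambda)$ sends $\widehat\rho(\mu)$ to $\widehat\rho(\lambda\mu\lambda^{-1})$. So $c(\lambda)$ preserves $A'$. Therefore $xc(\lambda)x^{-1}$ preserves $A$ and belongs to $\bG(k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
We may assume that $\Lambda$ is a companion of $\Gamma$. Take $x$ from Proposition \ref{prop:adele} and define
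$$q:\Lambda\to\bG(k),\qquad q(\lambda)=xc(\lambda)x^{-1}.$$
We will show that $q$ is injective and that its image is a lattice commensurable with $\Gamma$, of the same covolume. This assertion is unaffected if we multiply $x$ on the left by an element of $\bG(k)$. It is also unaffected if we replace $(\Lambda,x)$ by $(\gamma\Lambda\gamma^{-1},xc(\gamma)^{-1})$, where $\gamma\in\widehat\Gamma$.

\smallskip
\emph{Step 1: normalizing $x$.}
Choose a compact open subgroup $\cU_0\leqslant\cU$ which is a product of local subgroups and is such that $\bG(k)\cap\cU_0$ is torsion-free. Every narrow ray class contains infinitely many primes. So there is a prime $\mathfrak p$ at which $A$ splits and the factor of $\cU_0$ is $PGL_2(\cO_{k_\mathfrak p})$, such that $x\in\bG(k)\,w\,\cU_0$. Here $w$ has component $\left(\begin{smallmatrix}0&1\\ \varpi&0\end{smallmatrix}\right)$ at $\mathfrak p$, where $\varpi$ is a uniformizer, and is trivial elsewhere. We may assume that $x=wu$ with $u\in\cU_0$.

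The subgroup $\cI=\cU_0\cap w\cU_0w^{-1}$ is normalized by $w$. It is the stabilizer in $\cU_0$ of a point of the projective line over $\cO_k/\mathfrak p$. By strong approximation, $\Gamma\cap\cU_0$ acts transitively on this line. So $u\gamma^{-1}$ normalizes $\cI$ for some $\gamma\in\Gamma$. After conjugating $\Lambda$ by $\gamma$, we may assume that $x$ normalizes $\cI$.

Put $N_0=\bG(k)\cap\cI$. Then $\widehat N_0=c^{-1}(\cI)$ and $q(\Lambda_{N_0})\subseteq N_0$. Let $N$ be the intersection of all subgroups of index at most $j$ in $N_0$, where $j$ is so large that $N$ is fibred. Then $\Lambda_N$ is the intersection of all subgroups of index at most $j$ in $\Lambda_{N_0}$. Hence $q(\Lambda_N)\subseteq N$.

\smallskip
\emph{Step 2: $q(\Lambda_N)$ has finite index in $N$.}
The group $q(\Lambda_N)$ is not virtually abelian, because its closure in $\bG(\A)$ is conjugate to that of $N$. If it had infinite index in $N$, it would be a finitely generated non-elementary Kleinian group of infinite covolume. A compact core of its quotient manifold would then have negative Euler characteristic. So each subgroup of finite index $d$ in $q(\Lambda_N)$ would have first Betti number at least $d$.

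Let $\cI_1\geqslant\cI_2\geqslant\cdots$ be open normal subgroups of $\cI$ with trivial intersection, and set $N_i=N\cap\cI_i$. The group $\Lambda_{N_i}$ contains $\Lambda_N\cap\ker q$, so $q(\Lambda_{N_i})$ has index $|N:N_i|$ in $q(\Lambda_N)$. We would obtain
$$|N:N_i|\le b_1(q(\Lambda_{N_i}))\le b_1(\Lambda_{N_i})=b_1(N_i)\quad\text{for all }i.$$
But the first $L^2$-Betti number of the fibred group $N$ vanishes, so $b_1(N_i)/|N:N_i|\to0$ by L\"uck's approximation theorem \cite{Luck}. This is a contradiction.

\smallskip
\emph{Step 3: conclusion.}
By Lemma \ref{lem:self}, $q$ restricts to an isomorphism $\Lambda_N\to N$. So $\ker q$ is finite. It lies in $\ker c\leqslant\widehat N_0$, which is torsion-free. Hence $q$ is injective and
$$|q(\Lambda):N|=|\Lambda:\Lambda_N|=|\Gamma:N|.$$
Thus $q(\Lambda)$ is a lattice commensurable with $\Gamma$, of the same covolume. The last assertion of the theorem holds because there are only finitely many conjugacy classes of arithmetic lattices of bounded covolume \cite{Borel}.
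\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Keep the notation of the previous proof. Now $\bG=PGL_2$. It is enough to show that $x\in\bG(k)\,\cU$. Indeed, a conjugate of $q(\Lambda)$ then lies in $\bG(k)\cap\cU=\Gamma$, and it equals $\Gamma$ because the covolumes agree.

Since $\Lambda_N\cong N$, the group $\Lambda_N$ contains a subgroup $P'\cong\Z^2$. This is a virtual retract, so its closure in $\widehat N$ is isomorphic to $\widehat\Z^2$. By a theorem of Wilton and Zalesskii \cite[Thm. 9.3]{WZ}, every such subgroup of $\widehat N$ is conjugate into the closure of a cusp subgroup $P\leqslant N$. Conjugating $\Lambda$ and adjusting $x$, we may assume that $P'$ lies in this closure, which is $P\otimes\widehat\Z$.

Let $U\leqslant N$ be a finite index subgroup which retracts onto $P$, and take a non-trivial $\lambda\in P'$. Then $\lambda\in\Lambda_U$. By Theorem \ref{thm:regular}, the retraction extends to a map sending $\Lambda_U$ into $P$. This map fixes $\lambda$, so $\lambda\in P$.

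Thus $c(\lambda)=\lambda$ is a non-trivial unipotent element of $PGL_2(k)$, and so is $q(\lambda)=x\lambda x^{-1}$. All such elements are conjugate in $PGL_2(k)$. Hence $x\in\bG(k)\,\mathbf Z(\A)$, where $\mathbf Z$ is the centralizer of $\lambda$, a copy of the additive group. Since $k$ is dense in $\A$, we have $\mathbf Z(\A)=\mathbf Z(k)\,(\mathbf Z(\A)\cap\cU)$. So $x\in\bG(k)\,\cU$, as required.
\end{proof}

Corollary \ref{cor:Bianchi} now follows from Remark \ref{rem:examples}, together with the same argument for $PGL_2(\cO_k)$: this group contains the closed subgroup $PSL_2(\cO_k)$ with finite index, so it is closed as well.

\begin{proof}[Proof of Corollary \ref{cor:uniform}]
By Remark \ref{rem:examples}, $\Gamma=\cO^1/\{\pm1\}$ is a congruence lattice and equals $\bG(k)\cap\mathcal V$, where $\mathcal V$ is the image of $\widehat\cO^1$ in $\bG(\A)$. Let $\Lambda$ be a companion of $\Gamma$, and take $x$ and $q$ as in the proof of Theorem \ref{thm:lattice}. Since the narrow class number is odd, $x=yu$, where $y\in\bG(k)$ and $u$ lies in the image of $\widehat\cO^\times$. The element $u$ normalizes $\mathcal V$, and $c(\Lambda)\subseteq\mathcal V$. So $y^{-1}q(\Lambda)y\subseteq\bG(k)\cap\mathcal V=\Gamma$. The two lattices have the same covolume, hence $\Lambda\cong\Gamma$.
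\end{proof}

\end{document}
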